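\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Rec}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\epsilon}
\newcommand{\Cp}{\operatorname{cap}}
\newcommand{\rad}{\operatorname{rad}}

\begin{document}
\title{Toppling probabilities for the four dimensional sandpile}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Add a grain at the origin of the stationary Abelian sandpile on $\Z^4$. We prove that a vertex $x$ topples with probability asymptotic to $1/(4\pi^2|x|^2)$, and topples more than once with probability $o(|x|^{-2})$. The previous bounds differed by a factor $(\log|x|)^{1/3}$. We also show that the wave passing through $x$ is close in total variation to the tree of the origin in the $0$-wired spanning forest, conditioned to contain $x$. The proof rests on the slow recurrence of four dimensional loop-erased random walk.
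\end{abstract}

\section{Introduction}\label{sec:intro}

The Abelian sandpile is the basic model of self-organized criticality \cite{BTW,Dhar}. The burning bijection \cite{MD} ties it to uniform spanning trees, and hence to loop-erased random walk (LERW). One of the simplest quantities attached to an avalanche is the probability that a given distant vertex topples. The \emph{expected number} of topplings there is exactly a Green function. The probability is harder, because an avalanche is a succession of waves, and only the law of a single wave is explicit. For $d\ge5$ the probability and the expectation are comparable \cite{BHJ}. In the critical dimension $d=4$ the known bounds leave room for a logarithmic correction. We show that there is none, and we find the constant.

The results, Theorems \ref{thm:main} and \ref{thm:wave}, are stated in Section \ref{subsec:results}. Section \ref{subsec:outline} reduces them to three propositions and describes the ideas behind each.

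\subsection{The toppling probability}\label{subsec:results}

Let $D\subset\Z^4$ be finite, and let $\eta(x)\in\N=\{0,1,\dots\}$ be the number of grains at $x\in D$. A vertex with at least $8$ grains may \emph{topple}, sending one grain to each neighbor. Grains that leave $D$ are lost. Write $\deg_A(x)$ for the number of neighbors of $x$ in $A$. A configuration $\eta:D\to\{0,\dots,7\}$ is \emph{recurrent} if every nonempty $A\subset D$ contains a vertex $x$ with $\eta(x)\ge\deg_A(x)$. Let $\Rec_D$ be the set of recurrent configurations and $\nu_D$ the uniform measure on it.

As $D\uparrow\Z^4$, the measures $\nu_D$ converge weakly to a measure $\nu$ \cite{AJ}. Adding a grain at the origin to a sample of $\nu$ causes finitely many topplings almost surely \cite{JR}. Let $\mathsf n(x)$ be the number of topplings at $x$, and let $G$ be the Green function of simple random walk (SRW). Dhar's formula \cite{Dhar,JR} says that
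\begin{equation}\label{eq:dhar}
\E_\nu[\mathsf n(x)]=\frac{G(0,x)}8\sim\frac1{4\pi^2|x|^2}.
\end{equation}
Bhupatiraju, Hanson and J\'arai \cite{BHJ} proved that
\[
c|x|^{-2}(\log|x|)^{-1/3}\le\nu\{\mathsf n(x)\ge1\}\le C|x|^{-2}.
\]
Their lower bound counts only last waves. Hutchcroft and Sousi \cite[Section 1.2]{HS} found the logarithmic corrections for the four dimensional spanning tree, and listed the toppling probability as an open problem. The following theorem solves it.

\begin{theorem}\label{thm:main}
As $|x|\to\infty$ in $\Z^4$,
\[
\nu\{\mathsf n(x)\ge1\}\sim\frac1{4\pi^2|x|^2},\qquad \nu\{\mathsf n(x)\ge2\}=o(|x|^{-2}).
\]
\end{theorem}

An avalanche can be carried out in \emph{waves} \cite{IKP}. Topple the origin once, stabilize all other vertices, and repeat while the origin is unstable. A wave is the set of vertices that topple in one round. Each of them topples exactly once in that round. Let $\mathfrak T$ be the tree of the origin in the uniform spanning forest of $\Z^4$ with the origin wired to infinity. It is almost surely finite \cite{JR}.

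\begin{theorem}\label{thm:wave}
Condition on $\mathsf n(x)\ge1$, and let $W$ be the last wave containing $x$. With probability tending to one as $|x|\to\infty$, no other wave contains $x$, and all waves after $W$ stay within distance $|x|/\log|x|$ of the origin. The total variation distance between the law of $W$ and the law of the vertex set of $\mathfrak T$ given $x\in\mathfrak T$ tends to zero.
\end{theorem}

Our method gives no rate of convergence. For avalanches in other dimensions, see \cite{Hut} for $d\ge5$, \cite{LLS} for $d=3$ and \cite{BR} for $d=2$. We do not use the sandpile estimates of these papers.

\subsection{Outline of the proof}\label{subsec:outline}

Fix $z\in\Z^4$ and put $R=|z|$, $L=\log R$ and $B_r=\{x:|x|<r\}$. We work in a ball $\Lambda$ whose radius is sufficiently large in terms of $R$, and we set $\Lambda_0=\Lambda\setminus\{0\}$. To \emph{fire} the origin in $\xi\in\Rec_{\Lambda_0}$ is to add a grain at each of its neighbors and stabilize in $\Lambda_0$. This permutes $\Rec_{\Lambda_0}$. Let $F(\xi)$ be the wave, origin included, of the firing that produced $\xi$.

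Consider the pairs consisting of $\eta\in\Rec_\Lambda$ and one wave of its avalanche. Sending such a pair to the configuration $\xi$ on $\Lambda_0$ just after the wave is a bijection onto $\Rec_{\Lambda_0}$ \cite{IKP,JR,BHJ}. The wave is $F(\xi)$. The later waves are obtained by firing the origin again and again, and the avalanche stops at the first wave that misses a neighbor of the origin. Moreover,
\begin{equation}\label{eq:palm}
\frac{|\Rec_{\Lambda_0}|}{|\Rec_\Lambda|}=\frac{G_\Lambda(0,0)}8,\qquad
\nu_{\Lambda_0}\{z\in F\}=\frac{G_\Lambda(z,0)}{G_\Lambda(0,0)}\asymp R^{-2},
\end{equation}
where $G_\Lambda$ is the Green function of SRW killed outside $\Lambda$. Let $\bP$ be $\nu_{\Lambda_0}$ conditioned on $z\in F$. We write \emph{w.h.p.} for probability tending to one when first $\Lambda\uparrow\Z^4$ and then $R\to\infty$.

\begin{theorem}\label{thm:key}
Under $\bP$, w.h.p.\ all later waves of the avalanche lie in $B_{R/L}$.
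\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:wave}]
Every avalanche that topples $z$ has exactly one last wave containing $z$. So \eqref{eq:palm} gives
\[
\nu_\Lambda\{\mathsf n(z)\ge1\}=\tfrac18G_\Lambda(z,0)\,\bP\{\text{no later wave contains }z\}.
\]
Given that $z$ topples, the configuration after that last wave has the law $\bP$ conditioned on the event on the right. By Theorem \ref{thm:key} this event holds w.h.p. Since avalanches are finite under $\nu$, their law in $\Lambda$ converges in total variation as $\Lambda\uparrow\Z^4$. Likewise the law of $F$ converges to that of $\mathfrak T$. This proves both theorems, once we note that $\nu\{\mathsf n(z)\ge2\}\le\E_\nu[\mathsf n(z)]-\nu\{\mathsf n(z)\ge1\}$.
\end{proof}

Fix $a\ge7$ and let $N=\lceil L^a\rceil$. Starting from $\xi$, fire the origin $N$ times, whether or not the avalanche has stopped. Let $v(x)$ be the number of these $N$ waves that contain $x$, and put
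\[
U(r)=\max_{|x|\ge r}v(x).
\]

\begin{proposition}\label{prop:A}
For every $\eps>0$ there is an $a$ such that, for large $R$, with $\bP$-probability at least $1-\eps$ one of the $N$ waves misses a neighbor of the origin.
\end{proposition}

\begin{proposition}\label{prop:B}
There is an absolute constant $M\in\N$ such that, for all $a\ge7$ and $b\ge1$, we have $U(RL^{-b})\le M$ w.h.p.\ under $\bP$.
\end{proposition}

\begin{proposition}\label{prop:C}
Let $b_0=6(a+10)$ and $r=RL^{-b}$ with $b\ge b_0+1$. Then $U(rL^{b_0})\le\max\{U(r)-1,0\}$ w.h.p.\ under $\bP$.
\end{proposition}

Apply Proposition \ref{prop:B} with $b=Mb_0+1$, and then Proposition \ref{prop:C} $M$ times. This gives $U(R/L)=0$ w.h.p. Together with Proposition \ref{prop:A}, it proves Theorem \ref{thm:key}.

The idea behind all three propositions comes from Lawler, Sun and Wu \cite{LSW}, who built on \cite{Law}. A random walk path in $\Z^4$ is \emph{slowly recurrent}. Another walk hits it in the $k$th dyadic shell with probability of order $1/k$, and having avoided it so far barely affects the next shell. We apply this to a LERW path inside a wave. Each time the path topples, it loses grains at a rate given by its escape probabilities, and this loss is what stops later waves.

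In Section \ref{sec:waves} we compare the loss at the origin with the fluctuations of the heights, and obtain Proposition \ref{prop:A}. In Section \ref{sec:exposed} we show that LERW has exceptional points whose escape probability is bounded below. A vertex can lose at most seven grains, so a path through such points cannot topple many more times than its surroundings. This gives Proposition \ref{prop:B} in Section \ref{sec:bounded}. In Section \ref{sec:last} we remove the remaining levels one at a time. There we delay a sparse random set of edges in the burning algorithm, so that the path has no spare grains at these edges.

We also borrow several ideas from the sandpile literature. Burning in a chosen order appears in \cite{MD,CP,JW}. That a wave advances along a tree of the preceding wave, and can be stopped only at its boundary, was observed in \cite{PKI} and exploited in the plane in \cite{BR}.

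\section{Preliminaries}\label{sec:pre}

\subsection{Basic notations}

We write $B(x,r)=x+B_r$ and $G(x)=G(0,x)$. The letter $S$ denotes SRW, with law $\P^x$ when started at $x$. Let $H(x,V)$ be the probability that it hits $V$. For finite $V$, let $e_V(y)$ be the probability that SRW from $y\in V$ never returns to $V$, and let $\Cp(V)=\sum_ye_V(y)$. For a cube $Q$, $H_Q(V)$ is the average of $H(x,V)$ over $x\in Q$. All cubes are dyadic and have side at most $R$. We put
\[
\Delta f(x)=\sum_{y\sim x}(f(x)-f(y)),\qquad \langle f,g\rangle=\sum_xf(x)g(x).
\]
Constants $c,C$ may depend on fixed exponents such as $a$ and $b$. The constants $\kappa$, $C_0$, $C_1$ and $M$ are absolute.

\subsection{Estimates for simple random walk on $\Z^4$}

We use without comment the Harnack inequality, the local limit theorem and the following facts from \cite{LL}: $G(x)\asymp(1+|x|)^{-2}$, $\Cp(B_r)\asymp r^2$, and SRW from the center of a ball of radius $r$ exits at a given point with probability $O(r^{-3})$. We also use
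\begin{equation}\label{eq:lastexit}
H(x,V)=\sum_{y\in V}G(x,y)e_V(y),\qquad \P^x\{S[t,\infty)\cap V\ne\emptyset\}\le C\Cp(V)/t.
\end{equation}
The next estimates are due to Lawler; see \cite[Proposition 2.1 and Section 4.1]{LSW}. Let $S,S'$ be independent walks from $x,x'$, and let $2\le\alpha\le t$. Then
\begin{align}
\P\{S[0,t]\cap S[t+1,\infty)=\emptyset\}&\ge c/\sqrt{\log t},\label{eq:cut}\\
\P\{S[0,t]\cap S[t+t/\alpha,\infty)\ne\emptyset\}&\le C\log\alpha/\log t,\label{eq:long}\\
\P\{S[0,t]\cap S'[0,\infty)\ne\emptyset\}&\le C\log\Big(2+\frac{\sqrt t}{1+|x-x'|}\Big)\Big/\log t,\label{eq:two}\\
\E[\Cp(S[0,t])]&\le Ct/\log t.\label{eq:cap}
\end{align}

Let $\sigma_k$ be the exit time of $B_{2^k}$, and let $h_k(V)=\P^0\{S[\sigma_k,\sigma_{k+1}]\cap V\ne\emptyset\}$. The proofs of the next two lemmas follow those of \cite[Propositions 2.5 and 3.3]{LSW}.

\begin{lemma}\label{lem:slow}
Let $V=S[0,\infty)$. Uniformly in the starting point, the following hold.
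\begin{enumerate}
\item For every $x$ and $\rho\ge2$, $\P\{\sum_{y\in V\cap B_\rho}G(x,y)\ge\frac1{100}\log^3\rho\}\le Ce^{-c\log^2\rho}$.
\item If $Q$ has side at least $RL^{-b}$, then $\P\{H_Q(V\cap B_{RL^b})\ge\frac12L^{-3/4}\}\le C2^{-L^{1/5}}$.
\item $\E[h_k(V)]\le C/k$, and $\P\{h_k(V)\ge\delta\}\le Ce^{-c\delta k}$ for $\delta>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each of the three quantities is an increasing subadditive set function $\Psi$. Suppose $\Psi(\{y\})\le\theta$ for all $y$, and $\E[\Psi(V)]\le\theta$ for every starting point. When $\Psi(S[0,t])$ first reaches $3j\theta$, it overshoots by at most $\theta$. By the strong Markov property and Markov's inequality, it then reaches $3(j+1)\theta$ with probability at most $1/2$. Hence $\P\{\Psi(V)\ge3j\theta\}\le2^{-j}$. It remains to bound the means, since the bounds for single points are clear.

In the first case the mean is at most $C\log\rho$. In the second it is at most $C\log L/L$. To see this, note that $S$ visits $B_{RL^b}$ after time $R^2L^{2b+1}$ with probability $O(1/L)$. Also, all but a fraction $O(L^{-4})$ of $Q$ is at distance at least $RL^{-b-1}$ from $S_0$. Now apply \eqref{eq:two}.

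In the third case, cut the path between $\sigma_k$ and $\sigma_{k+1}$ into pieces of duration $4^k$. The $j$th piece exists with probability at most $Ce^{-cj}$. The position $Y_j$ at time $\sigma_k+j4^k$ satisfies $\sup_x\E[\log^2(2+2^k/(1+|Y_j-x|))]\le C$. So \eqref{eq:two} and the Cauchy--Schwarz inequality bound the mean by $C/k$.
\end{proof}

\begin{lemma}\label{lem:escape}
There is $C_0\ge1$ such that, if $h_k(V)\le1/(4C_0)$ for all $k\ge k_0$, then
\[
\P^0\{S[\sigma_{k_0},\infty)\cap V=\emptyset\}\ge\exp\Big\{-4C_0\sum_{k\ge k_0}h_k(V)\Big\}.
\]
\end{lemma}

\begin{proof}
For $k>k_0$ let $p_k$ be the probability that $S[\sigma_{k_0},\sigma_k]$ avoids $V$, and let $p_{k_0}=1$. Given the walk up to time $\sigma_k$, the law of $S_{\sigma_{k+1}}$ is at most $C_0$ times its unconditional law. Hence $p_{k+1}-p_{k+2}\le C_0h_{k+1}(V)\,p_k$. By induction, $p_{k+1}/p_k\ge1-2C_0h_k(V)\ge1/2$ for all $k\ge k_0$.
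\end{proof}

\subsection{Sandpiles and spanning forests}

We recall some standard facts; see \cite{Jar}. Let $\eta\in\Rec_D$ and $\mathbf n:D^c\to\N$. To \emph{fire} $\mathbf n$ is to add $\sum_{y\sim x,\,y\notin D}\mathbf n(y)$ grains at each $x\in D$ and stabilize. The \emph{odometer} $u$ counts topplings on $D$ and equals $\mathbf n$ on $D^c$. The final configuration is $\eta-\Delta u$.

Firing permutes $\Rec_D$. Firings commute, and their odometers add. Under $\nu_D$, the mean of $u$ is the harmonic extension of $\mathbf n$. If we fire the indicator of a set $V\subset D^c$, the odometer is the indicator of a set, called the \emph{wave of $V$}. If $D'\subset D$, then $\eta|_{D'}\in\Rec_{D'}$, and $u$ is also the odometer for firing $u|_{(D')^c}$ in $\eta|_{D'}$. Finally, the least action principle says that for $s:\Z^4\to\N$,
\begin{equation}\label{eq:LA}
u\le s\text{ off }D'\quad\text{and}\quad\eta-\Delta s\le7\text{ on }D'\qquad\Longrightarrow\qquad u\le s.
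\end{equation}

A \emph{forest} of $D$ is a spanning forest rooted at $D^c$. Each vertex has a \emph{path} to its root, and is \emph{attached to} $V$ if that root lies in $V$. The \emph{descendants} of $x$ are the vertices whose paths contain $x$. There are $\det\Delta_D=|\Rec_D|$ forests, and a uniform one can be generated by Wilson's algorithm \cite{Wil}.

We \emph{explore} $\eta\in\Rec_D$ as follows. Initially $D^c$ is burnt. A directed edge is \emph{available} if it is untested, its tail is burnt and its head is not. At each step a \emph{rule} selects an available edge, as a function of the earlier tests and their outcomes. The test succeeds if exactly $8-\eta(x)$ edges into its head $x$ have now been tested. In that case $x$ burns and the tail becomes its parent. By recurrence every vertex eventually burns, so we obtain a forest.

To \emph{exhaust} edges of some kind is to test them until none is available. To exhaust \emph{from $V$} is to exhaust the edges whose tail is in $V$ or is attached to $V$. If a rule starts by exhausting from $V$, then $V$ together with the vertices attached to it is the wave of $V$.

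\begin{lemma}\label{lem:explore}
For any rule, the forest of $\eta\sim\nu_D$ is uniform. Let $\Gamma$ be a union of paths to $D^c$. Given that the forest contains $\Gamma$, the restriction $\eta|_{D\setminus\Gamma}$ has law $\nu_{D\setminus\Gamma}$.
\end{lemma}

\begin{proof}
If we know $\Gamma$ and $\eta|_{D\setminus\Gamma}$, we can replay the exploration, reading the outcomes at vertices of $\Gamma$ from their parents. This recovers $\eta$. Taking $\Gamma$ to be the whole forest shows that the map to forests is injective, hence bijective. For general $\Gamma$, restriction is an injection into $\Rec_{D\setminus\Gamma}$, and exactly $|\Rec_{D\setminus\Gamma}|$ forests contain $\Gamma$.
\end{proof}

Let $\rad(x)$ be the largest distance from $x$ to one of its descendants. For any $D$, the set of descendants of $x$ is stochastically dominated by $x+\mathfrak T$ \cite{LMS,Hut}. Indeed, run cycle popping with the same stacks, first with $x$ as an extra root. Vertices attached to $D^c$ stay so when $x$ ceases to be a root, and vertices attached to $x$ stay so when $D$ grows. Hutchcroft and Sousi \cite[Section 1.1]{HS} proved that $\mathfrak T$ reaches distance $s$ with probability at most $s^{-2}(\log s)^{1+o(1)}$. Hence, uniformly in $D$,
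\begin{equation}\label{eq:arm}
\P\{\rad(x)\ge s\}\le Cs^{-2}\log^2s,\qquad s\ge2.
\end{equation}

The \emph{weight} of a self-avoiding path $\beta=(\beta_0,\dots,\beta_k)$ is
\[
\mathsf w(\beta)=8^{-k}\prod_{i=0}^kG_{\Z^4\setminus\{\beta_0,\dots,\beta_{i-1}\}}(\beta_i,\beta_i).
\]
It is invariant under reversal, and it equals the sum of $8^{-|\pi|}$ over the finite walks $\pi$ with loop-erasure $\beta$. The infinite LERW from $\beta_0$ begins with $\beta$ with probability $\mathsf w(\beta)e_\beta(\beta_k)$; see \cite[Chapter 9]{LL}. For $\beta\subset D$, Cramer's rule gives
\begin{equation}\label{eq:weight}
\P\{\beta\text{ is part of a path of the forest}\}\le8\,|\Rec_{D\setminus\beta}|/|\Rec_D|\le\mathsf w(\beta).
\end{equation}

\subsection{The spine}

Explore $\xi\in\Rec_{\Lambda_0}$ by any rule that first exhausts from $\Lambda^c$. Firing $\Lambda^c$ undoes a firing of the origin, so $F(\xi)$ consists of $0$ and the vertices attached to it. On the event $z\in F$, the \emph{spine} $\gamma=(\gamma_0=0,\gamma_1,\dots,z)$ is the path of $z$, read from the origin. Put
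\[
D_\gamma=\Lambda\setminus\gamma,\qquad\omega=\xi|_{D_\gamma}.
\]
By Lemma \ref{lem:explore}, the law of $\gamma$ under $\bP$ does not depend on the rule, and \emph{given $\gamma$, the law of $\omega$ is $\nu_{D_\gamma}$}. From now on let $k_0=\lfloor\log_2L\rfloor$.

\begin{lemma}\label{lem:spine}
Fix $b\ge2$ and let $s=RL^{-b}$. Under $\bP$, the following hold w.h.p.
\begin{enumerate}
\item[(S1)] $\gamma\subset B_{RL}$, and $\sum_{y\in\gamma}G(x,y)\le L^3$ for all $x$.
\item[(S2)] $H_Q(\gamma)\le L^{-3/4}$ for every cube of side at least $s$ that meets $B_R$.
\item[(S3)] $\gamma$ does not return to $B_s$ after leaving $B_{sL}$.
\end{enumerate}
Moreover, for every $\eps>0$ there is an $a_0>0$ such that, for large $R$, with probability at least $1-\eps$,
\begin{equation}\label{eq:esc0}
\P^0\{S[\sigma_{k_0},\infty)\cap\gamma=\emptyset\}\ge L^{-a_0}.
\end{equation}
\end{lemma}

\begin{proof}
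As $\Lambda\uparrow\Z^4$, the law of $\gamma$ converges in total variation to $\mathsf w(\cdot)/G(z)$. This is the law of the loop-erasure of a walk $\pi$ from $0$ to $z$ chosen with probability $8^{-|\pi|}/G(z)$. The duration $t=|\pi|$ lies in $[R^2/K,KR^2]$ except with probability $C/K$. Split $\pi$ at time $\lfloor t/2\rfloor$ and reverse the second half. For each such $t$, the law of either half is at most $Ct^{-2}/G(z)$ times the law of SRW, and these factors sum to at most $CK$.

So it suffices to estimate probabilities for SRW from $0$ and from $z$, up to time $KR^2$, and then let $K\to\infty$. The inclusion in (S1), and (S3), follow from standard exit and hitting estimates. The sum in (S1) is controlled by Lemma \ref{lem:slow}(1) and a union bound over $x\in B_{R^2}$; more distant $x$ are trivial. Property (S2) follows from Lemma \ref{lem:slow}(2), as there are only $L^{O(1)}$ cubes.

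By Lemma \ref{lem:slow}(3), w.h.p.\ $h_k(\gamma)\le1/(4C_0)$ for all $k\ge k_0$. For SRW, the sum of $h_k$ over $2^{k_0}\le2^k\le R^2$ has mean $O(\log L)$. On (S1) the remaining terms sum to $o(1)$. Markov's inequality and Lemma \ref{lem:escape} now give \eqref{eq:esc0}.
\end{proof}

\section{Exposed points of loop-erased random walk}\label{sec:exposed}

At a typical point of a random walk path, the escape probability tends to zero. In this section we find points where it does not. We thin the path at small scales, at a small polynomial cost. By slow recurrence, the remaining scales then cost only a constant factor.

\subsection{One point}

\begin{lemma}\label{lem:one}
There is $\kappa>0$ such that the following holds for large $T$. Let $S$ be a two-sided SRW. With probability at least $\kappa$, there is a time $t\in[0,T^{1/4}]$ with
\[
S[-T,t]\cap S[t+1,T]=\emptyset\qquad\text{and}\qquad e_{S[-T,T]}(S_t)\ge\kappa.
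\]
\end{lemma}

\begin{proof}
Let $\theta,\eps>0$ be small and let $k=\lfloor\eps\log T\rfloor$. Define
\[
d_1=k,\qquad a_i=\lceil\theta i\,d_i/k\rceil,\qquad d_{i+1}=d_i+a_i,\qquad1\le i\le k.
\]
Then $a_i\le d_i/2$ and $\log(d_i/k)\ge\theta i(i-1)/(4k)$. In particular $d:=d_{k+1}\ge T^{\theta\eps/5}$, while $\tau:=k+\sum a_i^2\le T^\eps$.

Call a walk of duration $\tau$ \emph{thin} if it starts with $k$ steps in the first coordinate direction, and continues with $k$ pieces as follows. The $i$th piece has duration $a_i^2$ and capacity at most $Ca_i^2/\log(1+a_i)$. Its first coordinate gains at least $a_i$ and never drops more than $a_i$ below its initial value. By \eqref{eq:cap} and the invariance principle, each piece has probability bounded below if $C$ is large. So a walk is thin with probability at least $c^k$.

An independent walk from $0$ never returns to the first axis with some probability $c_0>0$. The $i$th piece is at distance at least $d_i/2$ from $0$, so it is hit with probability at most $Ca_i^2/(d_i^2\log(1+a_i))$. The terms with $a_i=1$ or $i<2/\theta$ sum to $o(1)$. For the other terms, $a_i/d_i\le2\theta i/k$ and $\log(1+a_i)\ge\theta i^2/(8k)$, so each is at most $C\theta/k$. Fix $\theta$ so that the total is at most $c_0/4$. Splitting according to whether $a_i\le\sqrt d$, we also see that a thin walk has capacity $o(d^2)$.

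Say that $0$ is a \emph{thin time} if $(S_t)_{0\le t\le\tau}$ and $(-S_{-t})_{0\le t\le\tau}$ are both thin. Condition on such a realization of $S[-\tau,\tau]$. Its two halves meet only at $0$. Consider three independent walks: the two continuations of $S$, and a test walk from $0$. They start at mutual distance at least $d$. We claim that, with probability at least some $c_1>0$, all of the following hold:
\begin{itemize}
\item the whole test walk and the first $2T$ steps of the two continuations are pairwise disjoint;
\item each continuation avoids the opposite thin half;
\item the test walk avoids $S[-\tau,\tau]$ at positive times.
\end{itemize}

Let $t_0=d^2$ and $t_{j+1}=\lceil t_j^{1+\delta}\rceil$, where $\delta>0$ is a small constant. Boundedly many $t_j$ lie below $2T$. The second condition fails with probability $o(1)$. By \eqref{eq:two} and the choice of $\theta$, the first and third hold up to time $t_0$ with probability at least $c_0/2-o(1)$. At time $t_j$, the three walks are at mutual distance at least $\sqrt{t_j}/\log t_j$ with probability $1-o(1)$. In that case \eqref{eq:two} shows that they are disjoint during $[t_j,t_{j+1}]$ with conditional probability at least $1-C\delta\ge1/2$. Any other violation requires one walk, after some time $t_j$, to hit a thin half or the first $t_j$ steps of another walk. This has probability $o(1)$ by \eqref{eq:lastexit} and \eqref{eq:cap}. The claim follows.

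Consequently a thin time has the two properties in the lemma, with $c_1/2$ in place of $\kappa$, with conditional probability at least $c_1/2$. The times $0,2\tau,4\tau,\dots$ are thin independently, with a common probability $p\ge T^{-C\eps}$ that tends to $0$. Use the first $J=\lfloor c_1/(2p)\rfloor$ of them. They lie in $[0,T^{1/4}]$ if $\eps$ is small. By Bonferroni's inequality, one of them succeeds with probability at least $Jpc_1/2-J^2p^2/2$, which is bounded below.
\end{proof}

\subsection{Many points}

Let $\sqrt R\le\rho\le R$, let $n$ be an integer with $L^4\le n\le L^{O(1)}$, and put $\ell=\rho/n^6$. A \emph{$\rho$-path} is a self-avoiding path from a vertex $y$ to its first exit from $B(y,\rho)$. A vertex $x$ of such a path $\beta$ is \emph{exposed} if it has a neighbor $w$ from which SRW leaves $B(w,\ell)$ before hitting $\beta$ with probability at least $\kappa$. We call $\beta$ \emph{good} if it has at least $\rho^2/L^9$ vertices, and has $n$ exposed vertices at mutual distance at least $\rho/n^4$.

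\begin{lemma}\label{lem:good}
The $\rho$-paths from a given vertex have total weight at most $C\rho$. For large $R$, those that are not good have total weight at most $R^{-10}$.
\end{lemma}

\begin{proof}
From the tip of a $\rho$-path, SRW escapes the ball with probability at least $c/\rho$. So $\mathsf w(\beta)$ is at most $C\rho$ times the probability that the loop-erasure of an infinite SRW $S$ begins with $\beta$. It therefore suffices to show that this initial $\rho$-path is good with probability $1-O(R^{-12})$. Assume $S_0=0$, and cut time into blocks $[jT,(j+1)T)$ with $T=\lceil\rho^2/L^8\rceil$.

\emph{Successful blocks.} Call $t\in[T/3,2T/3]$ a cut time of the first block if $S[0,t]\cap S[t+1,T]=\emptyset$. Call the block \emph{successful} if it has at least $T/L$ cut times, and $2n$ of them give points $x$ at mutual distance at least $\rho/n^4$ with $e_{S[0,T]}(x)\ge\kappa$. In that case select $2n$ such points by a fixed procedure. Define the same notions for the other blocks by shifting time.

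A block is successful with probability at least some $c_2>0$. To check the first requirement, count the times $t$ in the middle third that separate the preceding $T/L^2$ steps from the following $T/L^2$ steps. By \eqref{eq:cut}, finite range dependence and Chebyshev's inequality, there are at least $cT/\sqrt L$ of them w.h.p. By \eqref{eq:long}, the expected number of these that are not cut times is $O(T\log L/L)$. For the second requirement, apply Lemma \ref{lem:one} at $\lceil4n/\kappa\rceil$ equally spaced times in $[T/3,T/2]$. With probability at least $\kappa/2$, at least $2n$ of these attempts succeed. By the local limit theorem, the positions at the chosen times are at mutual distance at least $2\rho/n^4$ w.h.p.

\emph{A regularity event.} The following properties hold with probability $1-O(R^{-12})$. The walk avoids $B_\rho$ after time $R^{20}$. Each block starting by time $2R^{20}$ has diameter at most $L\sqrt T$. For each successful one, the rest of the walk visits $B(x,2\ell)$ for at most $n$ of the selected points $x$. For the last property, note that the walks before and after the block are independent of it, and that from one of these balls another is hit with probability $O(n^{-3})$.

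\emph{A successful block survives the erasure.} Loop-erasure partitions time into intervals $[s,t]$ with $S_s=S_t$, one for each vertex of the erased path. Call such an interval \emph{long} if $t-s\ge T/3$, and call a block \emph{free} if it meets no long interval. A cut time of a free block is the right end of its interval, so it gives a vertex of the erased path.

List the long intervals and the free blocks in order of time, and call them \emph{items}. Each item starts in the block where the previous one ends or in the next block. For a free block only the second option is possible. Let $q_j$ be the probability that $S_s=S_t$ for some $s\le2T$ and some $t$ with $t-s\ge T/3$ and $|t-s-jT|\le T$. Then $q_j\le C/L$ by \eqref{eq:long}, and $q_j\le C(1+j)^{-2}$ by a first moment bound. Hence $\sum_jq_j=o(1)$.

Now prescribe the types of the first $m=\lceil L^2\rceil$ items and the blocks in which they start and end. Bound the probability that the prescribed loops occur in this order, and that the prescribed free blocks are unsuccessful, by using the strong Markov property at the earliest completion of each loop. Summing over the prescriptions, we find that none of the first $m$ items is a successful free block with probability at most
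\[
\Big(1-c_2+2\sum_jq_j\Big)^m\le e^{-cL^2}.
\]
Once the long loops are removed, the walk up to the end of these items consists of pieces of at most $2m$ blocks. On the regularity event, induction on the items shows that it stays within distance $2mL\sqrt T<\rho$ of the origin. So the cut points of a successful free block lie on the initial $\rho$-path, and at least $n$ of its selected points are exposed.
\end{proof}

By \eqref{eq:weight} and Lemma \ref{lem:good}, for a uniform forest of any $D$ and each $\rho\in[\sqrt R,R]$,
\begin{equation}\label{eq:length}
\P\Big\{\begin{array}{c}\text{some path of the forest contains a $\rho$-path}\\\text{that starts in $B_R$ and has fewer than $\rho^2/L^9$ vertices}\end{array}\Big\}\le R^{-5}.
\end{equation}

\begin{corollary}\label{cor:dead}
Let $R^{3/4}\le s$ and $10s\le s'\le R$. In a uniform forest of any $D$, the probability that the path of some vertex outside $B_{s'}$ meets $B_s$ is at most $CL^{11}(s/s')^2$.
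\end{corollary}

\begin{proof}
Such a path contains an $(s/2)$-path starting near the sphere of radius $2s$, and every vertex $x$ of it has $\rad(x)\ge s'/2$. By \eqref{eq:arm}, the expected number of such vertices in $B_{3s}$ is at most $Cs^4L^2/(s')^2$. Now use \eqref{eq:length} and Markov's inequality.
\end{proof}

In particular, the same bound holds for the probability that the wave of a set $V\subset B_s\setminus D$ leaves $B_{s'}$.

\section{The number of waves}\label{sec:waves}

\subsection{A variance bound}

\begin{lemma}\label{lem:var}
Let $\rho\ge2$ and suppose $|f|\le G\,1_{B_\rho}$. For every finite $D$, the variance of $\langle f,\eta\rangle$ under $\nu_D$ is at most $C\log^{11}\rho$.
\end{lemma}

\begin{proof}
We may assume that $\rho$ is large. Let $\mu_D(x)$ be the mean of $\eta(x)$. By \cite{Pri} (see also \cite{LP}),
\[
\mu_D(x)=\tfrac72+\tfrac12\sum_{y\sim x}\P\{y\text{ is a descendant of }x\}.
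\]
Indeed, explore with the edges into $x$ tested last. If $j$ neighbors remain unburnt at that moment, then they are the descendants among the neighbors, and $\eta(x)$ is uniform on $\{j,\dots,7\}$.

Let $A\subset D\setminus\{x\}$, and let $\tau$ be the exit time of $D\setminus A$. Generate the path of $y$ in $D$ and in $D\setminus A$ from the same walk. If exactly one of the two paths contains $x$, then $S_\tau\in A$. Moreover, after time $\tau$ the walk either visits $x$, or returns to a vertex that it occupied before a visit to $x$ made before $\tau$. Put $\phi(x)=G(x)\log(2+|x|)$. Since $\sum_wG(x,w)^2G(w,x')\le C\phi(x'-x)$, we get
\begin{equation}\label{eq:mean}
|\mu_D(x)-\mu_{D\setminus A}(x)|\le C\sum_{|y-x|\le1}\E^y[\phi(S_\tau-x);S_\tau\in A].
\end{equation}

We first reduce to the case $D\subset B_{\rho^{10}}$. Condition on the union $\Gamma$ of the paths of all vertices outside $B_{\rho^{10}}$. By \eqref{eq:arm}, $\Gamma$ meets $B_{\rho^2}$ with probability $O(\rho^{-11})$, while $|\langle f,\eta\rangle|\le C\rho^2$ always. If $\Gamma$ misses $B_{\rho^2}$, then by Lemma \ref{lem:explore} the conditional law of $\langle f,\eta\rangle$ is its law under $\nu_{D\setminus\Gamma}$. By \eqref{eq:mean} its mean has changed by $O(1)$. This gives the reduction.

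Use the rule that tests edges in order of the depth of their tail in the forest, breaking ties by a fixed ordering. Then $\eta(x)$ is determined by the parent of $x$ and the depths of its neighbors. Reveal the forest by Wilson's algorithm. Let $\pi_i$ be the set of vertices added at step $i$, and let $D_i$ be the set remaining. We claim that step $i$ changes the conditional expectation of $\langle f,\eta\rangle$ by at most
\begin{equation}\label{eq:incr}
C\log^2\rho\sum_{y\in\pi_i}G(y).
\end{equation}
This is clear for the contribution of $x\in\pi_i$. For $x\in D_i$, the conditional mean of $\eta(x)$ changes from $\mu_{D_{i-1}}(x)$ to $\mu_{D_i}(x)$. Here we use \eqref{eq:mean} and the bound $\sum_{x\in B_\rho}G(x)G(x,y)\phi(y-x)\le C G(y)\log^2\rho$.

Finally, suppose $x$ was revealed earlier. Generate the paths of its neighbors in $D_{i-1}$ and in $D_i$ from the same walks. They agree unless one of these walks leaves $D_i$ through $\pi_i$. So the conditional mean of $\eta(x)$ changes by at most $C\,\P^x\{S_{\tau^+}\in\pi_i\}$, where $\tau^+$ is the first positive time outside $D_i$. By reversibility and the superharmonicity of $G$,
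\[
\sum_{x\notin D_i}G(x)\,\P^x\{S_{\tau^+}=y\}=\E^y[G(S_{\tau^+})]\le G(y),\qquad y\in\pi_i.
\]
This proves \eqref{eq:incr}.

Let $K(y)$ be the largest sum of $G$ along a forest path from a descendant of $y$ to $y$. Then
\[
\sum_i\Big(\sum_{y\in\pi_i}G(y)\Big)^2\le2\sum_{y\in D}G(y)K(y).
\]
By Lemma \ref{lem:slow}(1), except on an event of probability $O(\rho^{-100})$, the sum of $G(x,\cdot)$ along every path of the forest is at most $C\log^3\rho$ for all $x\in B_{\rho^{10}}$. Use this with $x=y$ if $\rad(y)\le|y|/2$, and with $x=0$ otherwise. In both cases $K(y)\le CG(y)(1+\rad(y)^2)\log^3\rho$. Hence $\E[K(y)]\le CG(y)\log^6\rho$ by \eqref{eq:arm}. Since $\sum_{y\in D}G(y)^2\le C\log\rho$, the lemma follows from the orthogonality of martingale increments.
\end{proof}

\subsection{Proof of Proposition \ref{prop:A}}

Suppose that all $N$ waves contain all neighbors of the origin. Then $\Delta v(0)=0$. At any other vertex of $\Lambda$, $\Delta v$ is a difference of two heights, so $\Delta v\le7$. Writing $\sigma=\sigma_{k_0}$, we obtain
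\begin{equation}\label{eq:noloss}
\E^0[v(S_\sigma)]\ge N-\E^0[\sigma]\ge N-CL^2.
\end{equation}

Condition on a spine satisfying (S1) and \eqref{eq:esc0}, and take $a=a_0+7$. Fire $\gamma$ $N$ times in $\omega$. Let $u$ be the odometer and $\omega'$ the resulting configuration. By \eqref{eq:LA} we have $v\le u$. Let $\tau$ be the first time from $\sigma$ on at which $S$ is outside $D'=D_\gamma\cap B_{R^2}$. Since $\Delta u=\omega-\omega'$ on $D'$,
\[
\E^0[u(S_\sigma)]=\E^0[u(S_\tau)]+\langle f,\omega-\omega'\rangle,\qquad f(x)=\tfrac18\E^0[G_{D'}(S_\sigma,x)]\le G(x).
\]
Exits through $\gamma$ contribute at most $N(1-L^{-a_0})\le N-L^7$ to the first term. The contribution of the other exits has mean at most $N\max_{|x|\ge R^2}H(x,\gamma)=o(1)$. Both $\omega$ and $\omega'$ have law $\nu_{D_\gamma}$. So the second term has mean zero, and its variance is $O(L^{11})$ by Lemma \ref{lem:var}. Thus $\E^0[v(S_\sigma)]\le N-L^7/2$ w.h.p., and then \eqref{eq:noloss} fails.\qed

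\section{From many topplings to boundedly many}\label{sec:bounded}

\subsection{Comparison with local averages}

For $R^{3/4}\le r\le R/L$, put
\[
\rho=\frac r{6(N+1)},\qquad n=N^4,\qquad\ell=\rho/n^6.
\]
Let $\mathcal Q_r$ be the family of cubes with side in $[\ell,2\ell)$ that meet $B_{2r}\setminus B_{r/3}$. Let $\bar v_r$ be the largest average of $v$ over a cube of $\mathcal Q_r$.

\begin{lemma}\label{lem:plateau}
There is an absolute constant $C_1$ such that, for large $R$,
\[
\nu_{\Lambda_0}\{U(r)>C_1(1+\bar v_r)\}\le R^{-4}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a path on which $v$ is constant.} Let $\xi$ belong to the event in the lemma. The function $U$ is nonincreasing, with values in $\{0,\dots,N\}$. Divide $[r/2,r]$ into $N+1$ equal intervals. On one of them, say $[r',r'+3\rho]$, $U$ is equal to a constant $m\ge U(r)\ge1$. Put
\[
P=\{x:|x|\ge r'+1,\ v(x)=m\},\qquad\xi'=\xi-\Delta v.
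\]
All neighbors of $P$ have $v\le m$. So if $x\in P$ has $j$ neighbors with $v<m$, then $\xi'(x)\le7-j$.

Explore $\xi'|_P\in\Rec_P$ in a fixed order, testing first the edges from vertices with $v<m$. All of these tests fail, so every path of the resulting forest ends in $B_{r'+1}$. Some such path starts outside $B_{r'+3\rho}$. It therefore contains a $\rho$-path $\beta\subset P$ that starts within distance one of the sphere of radius $r'+2\rho$. Choose one such $\beta$, and put $D=\Lambda_0\setminus\beta$ and $\zeta=\xi|_D\in\Rec_D$.

\emph{Step 2: counting.} We can recover $\xi$ from $m$, $r'$, $\beta$, $\zeta$ and the value of $\xi'$ at the tip of $\beta$. Indeed, $v$ is the odometer for firing the origin $N$ times and $\beta$ $m$ times in $\zeta$. So these data determine $v$, the set $P$, the rule, and $\xi'$ off $\beta$. Replaying the exploration gives $\xi'$ on $\beta$, and then $\xi=\xi'+\Delta v$.

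In Step 3 we show that, for each $m$ and each good $\beta$, the configurations $\zeta$ that can occur have $\nu_D$-probability at most $e^{-L^2}$. There are at most $CN^2R^4$ choices of $m$, $r'$ and the starting point of $\beta$. By \eqref{eq:weight} and Lemma \ref{lem:good}, the probability in the lemma is then at most $CN^2R^4(R^{-10}+Re^{-L^2})$, as required.

\emph{Step 3: the loss at exposed vertices.} Fix a good $\beta$, with separated exposed vertices $x_1,\dots,x_n$ and corresponding neighbors $w_1,\dots,w_n$. Let $\lambda_i$ be the exit distribution of SRW from $w_i$, from a ball centered at $w_i$ whose radius is a uniform integer in $[\ell/2,\ell]$. Then $\lambda_i\le C\ell^{-4}$.

Let $\zeta\sim\nu_D$, and let $W$ be the wave of either $\{0\}$ or $\beta$. Put $\iota=0$ in the first case and $\iota=1$ in the second. We claim that, except with probability $Ce^{-cn^{1/3}}$,
\begin{equation}\label{eq:lln}
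\sum_{i=1}^n1_W(w_i)\le\iota(1-\kappa)n+\sum_{i=1}^n\lambda_i(W)+3n^{2/3}.
\end{equation}
Sample independent points $y_i\sim\lambda_i$, and generate $W$ by Wilson's algorithm from $w_1,y_1,w_2,y_2,\dots$ Just before the $i$th pair, let $g(x)$ be the conditional probability that $x\in W$. Suppose no earlier branch meets $B(w_i,\ell)$. Then $g$ is harmonic on $B(w_i,\ell)\setminus\beta$ and equals $\iota$ on $\beta$. Since $x_i$ is exposed,
\[
g(w_i)\le\iota(1-\kappa)+\langle\lambda_i,g\rangle.
\]
A walk from one ball hits another with probability $O(n^{-3})$. So the number of indices $i$ whose ball is met by an earlier branch has a bounded exponential moment. Now \eqref{eq:lln} follows from Azuma's inequality for $\sum_i(1_W(w_i)-1_W(y_i))$, together with Hoeffding's inequality for $\sum_i1_W(y_i)$ given $W$.

The odometer $v$ is a sum of $N+m$ such waves, and each starts from a configuration with law $\nu_D$. So \eqref{eq:lln} holds for all of them except with probability $e^{-L^2}$. Suppose it does, and that $\zeta$ arises as in Step 1. Then $\Delta v(x_i)\le7$, and $v\le m=v(x_i)$ at the neighbors of $x_i$. Hence $v(w_i)\ge m-7$. Summing \eqref{eq:lln} over the waves and dividing by $n$ gives
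\[
m-7\le(1-\kappa)m+C\bar v_r+6Nn^{-1/3}.
\]
This contradicts $m>C_1(1+\bar v_r)$ if $C_1$ is a large absolute constant.
\end{proof}

\subsection{Proof of Proposition \ref{prop:B}}

We first use slow recurrence to show that the waves of the spine are sparse.

\begin{lemma}\label{lem:sparse}
Let $\gamma$ satisfy \textup{(S1)} and \textup{(S2)}, and let $Q$ be a cube as in \textup{(S2)}. Let $W$ be the wave of a subset of $\gamma$ under $\nu_{D_\gamma}$. For each $k\in\N$,
\[
\P\{|W\cap Q|\ge L^{-1/2}|Q|\}\le C_kL^{-k/4}.
\]
\end{lemma}

\begin{proof}
Run Wilson's algorithm with walks $S^1,\dots,S^k$ from independent uniform points of $Q$. Put $R_j=RL^{1+jk}$. Call $S^j$ regular if it does not return to $B_{R_{j-1}}$ after leaving $B_{R_j}$, and if $H_Q(S^j[0,\infty)\cap B_{R_k})\le L^{-3/4}$. By Lemma \ref{lem:slow}(2), all $k$ walks are regular except with probability $O(L^{-2k})$.

Suppose they are regular and all start in $W$. By induction, the $j$th branch lies in $B_{R_j}$. Hence $S^j$ hits either $\gamma$ or the part of an earlier walk inside $B_{R_k}$. Given regular earlier walks, this has probability at most $kL^{-3/4}$. So the $k$th moment of $|W\cap Q|/|Q|$ is at most $C_kL^{-3k/4}$, and Markov's inequality finishes the proof.
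\end{proof}

Let $r=RL^{-b}$ with $b\ge1$, let $s=rL^{-a-10}$, and fix an integer $m\le N$. In $\omega$, fire $\gamma\cap B_s$ $N$ times, and then fire $\gamma\setminus B_s$ $m$ times. If $U(s)\le m$, then by \eqref{eq:LA} the resulting odometer is at least $v$. Given $\gamma$, each of these waves starts from a configuration with law $\nu_{D_\gamma}$.

By Corollary \ref{cor:dead}, w.h.p.\ the first $N$ waves stay in $B_{r/4}$. By Lemma \ref{lem:sparse} with $k$ large, w.h.p.\ each of the other $m$ waves has density at most $L^{-1/2}$ in every cube of $\mathcal Q_r$. By \eqref{eq:palm}, the event in Lemma \ref{lem:plateau} has $\bP$-probability $O(R^{-2})$. So w.h.p.\ under $\bP$,
\[
U(rL^{-a-10})\le m\qquad\Longrightarrow\qquad U(r)\le C_1(1+mL^{-1/2}).
\]
Start at a sufficiently small radius from the trivial bound $U\le N$, and apply this implication $\lceil2a\rceil+1$ times. This proves the proposition with $M=\lceil2C_1\rceil$.\qed

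\section{From boundedly many topplings to none}\label{sec:last}

In this section we prove Proposition \ref{prop:C}. Let $r$ be as in its statement, and put $r_j=rL^{j(a+10)}$ for $0\le j\le6$. The bound in Corollary \ref{cor:dead} is $o(1/N)$ whenever $s\le r_jL$ and $s'\ge r_{j+1}/2$.

We explore $\xi$ by the following \emph{radial rule}. In each stage, the first permitted edge in a fixed ordering is tested.
\begin{enumerate}
\item Exhaust from $\Lambda^c$.
\item Exhaust the edges with head in $B_{r_3}$.
\item Exhaust the edges with head outside $B_{r_2}$.
\item Exhaust all remaining edges.
\end{enumerate}
Let $Z$ be the part of the spine before its first exit from $B_{r_3}$. Let $A(\xi)$ be the wave of $Z$ in $\xi|_{\Lambda\setminus Z}$. The rest of the spine belongs to this wave only where it actually topples.

\subsection{A second wave is blocked}

\begin{lemma}\label{lem:block}
Under $\bP$, w.h.p.\ $A(\xi)\subset B_{r_6}$.
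\end{lemma}

\begin{proof}
\emph{Step 1: a rule with delayed edges.} Let $p=L^{40}/r_5^2$. Independently of $\xi$, mark each vertex outside $B_{2r_4}$ with probability $8p$. At each marked vertex, mark one of the eight incoming edges, chosen uniformly.

Follow the radial rule until, for the first time, a vertex outside $B_{r_4}$ is burnt and attached to $0$. Read its path from the origin, and let $Z'$ be the part before the first exit from $B_{r_3}$. From then on, write $\cB$ for the current burnt set. Let $A_\cB$ consist of $Z'$ and the vertices that topple when $Z'$ is fired and only vertices of $\cB$ are allowed to topple. The heights on $\cB$ are known, so $A_\cB$ is determined by the history. Call an available marked edge \emph{eligible} if every burnt neighbor of its head lies in $A_\cB$.

Continue the exploration as follows. Test an unmarked edge whenever one is available. Otherwise test an eligible edge, if there is one. Otherwise test any available edge.

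For fixed marks, this is a rule. So its spine $\gamma$ is independent of the marks, and given both, $\omega$ has law $\nu_{D_\gamma}$. Apply Corollary \ref{cor:dead} to the part of the forest off the spine. For this rule and for the radial rule alike, w.h.p.\ no vertex outside $B_{r_4}$ joins the spine inside $B_{r_3}$. Hence w.h.p.\ $Z'=Z$, and $Z'$ is an initial segment of $\gamma$. We work on this event, and we assume (S1)--(S3) at the scales used below.

Let $t^*$ be the first time at which no unmarked or eligible edge is available. Consider a vertex $x$ that is then unburnt and has $j$ burnt neighbors. If all $j$ edges into $x$ have failed, then $\xi(x)\le7-j$. Otherwise $j-1$ of them have failed and the remaining one is ineligible. In that case $\xi(x)\le8-j$ and $\deg_{A_\cB}(x)\le j-1$. Either way $\xi(x)+\deg_{A_\cB}(x)\le7$. Therefore $A(\xi)=A_\cB\subset\cB$ at time $t^*$.

Let $\gamma^*=\gamma\cap(B_{r_5}\setminus B_{2r_4})$. Let $I$ be the set of $x\in\gamma^*$ whose incoming spine edge is marked. Each vertex of $\gamma^*$ belongs to $I$ independently with probability $p$. It suffices to prove that
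\begin{equation}\label{eq:goal}
\text{w.h.p.\ some vertex of $I$ is unburnt at time $t^*$.}
\end{equation}
Indeed, the spine beyond that vertex is then unburnt too, so $A(\xi)\cap\gamma\subset B_{r_5L}$ by (S3). By \eqref{eq:LA}, $A(\xi)$ lies in the wave of $\gamma\cap B_{r_5L}$ in $\omega$. By Corollary \ref{cor:dead}, this wave lies in $B_{r_6}$ w.h.p.

\emph{Step 2: two forests.} For $x=\gamma_{i+1}$, write $\gamma^x=\{\gamma_0,\dots,\gamma_i\}$. We explore $\omega$ in two ways. By Lemma \ref{lem:explore}, each gives a uniform forest of $D_\gamma$ that is independent of the marks.

In the first, exhaust from $\gamma_0,\gamma_1,\dots$ in turn. Let $A_x$ be the set of vertices attached to $\gamma^x$. This is the part in $D_\gamma$ of the wave of $\gamma^x$.

In the second, exhaust from $\Lambda^c$. Then, for $i=0,1,\dots$, exhaust the unmarked edges from $\{\gamma_0,\dots,\gamma_i\}$, and finally test the rest. For $x=\gamma_{i+1}$, let $E_x$ be the set of vertices of $D_\gamma$ burnt by the end of round $i$. It consists of the vertices attached to $\Lambda^c$, and those attached to $\gamma^x$ by a path with no marked edge.

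Suppose $x\in I$ burns before $t^*$. Just before the successful test, $\cB\cap\gamma=\gamma^x$ and no unmarked edge is available. Hence $E_x\subset\cB$ and $A_\cB\cap D_\gamma\subset A_x$. The tested edge is eligible, so
\begin{equation}\label{eq:nec}
w\in E_x\ \Longrightarrow\ w\in A_x\qquad\text{for every neighbor $w\in D_\gamma$ of $x$.}
\end{equation}
We will contradict \eqref{eq:nec} by counting in each forest separately. We never need their joint law.

\emph{Step 3: a scale at which escape is decided.} By (S2) and the Harnack inequality, we have the following fact. If $x\in B_{r_5}$, $r_5L^{-140}\le s\le r_5$, and $0\le g\le H(\cdot,\gamma)$ is harmonic on $B(x,s)$, then
\begin{equation}\label{eq:harn}
g\le CL^{-3/4}\quad\text{on }B(x,s/2).
\end{equation}
By \eqref{eq:length} and \eqref{eq:palm}, w.h.p.\ at least $r_5^2L^{-10}$ vertices $x\in\gamma$ satisfy $r_5/4\le|x|\le r_5/2$. For each of them, $\sum_{y\in\gamma}G(x,y)e_\gamma(y)=1$. By \eqref{eq:harn}, the terms with $y\notin\gamma^*$ contribute at most $1/2$. Sum over these $x$ and use (S1). This gives the first of the bounds below, and (S1) alone gives the second:
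\begin{equation}\label{eq:mass}
\sum_{y\in\gamma^*}e_\gamma(y)\ge r_5^2L^{-14},\qquad|\gamma^*|\le r_5^2L^4.
\end{equation}

Define
\[
m(s)=\sum_{x\in\gamma^*}\P^x\{S\text{ leaves }B(x,s)\text{ before returning to }\gamma\}.
\]
This function is nonincreasing and lies between the two bounds in \eqref{eq:mass}. So there is an $s\in[r_5L^{-140},r_5L^{-100}]$, depending only on $\gamma$, with $m(s)\ge m(s/4)/2$. Fix it.

For $x\in\gamma^*$, choose the neighbor $w_x\in D_\gamma$ that maximizes the probability $q_x$ of leaving $B(x,s)$ before hitting $\gamma$. Discard any $x$ that has no neighbor in $D_\gamma$. Then $\sum_xq_x\ge m(s)$. Let $q_x'$ be the probability that SRW from $w_x$ leaves $B(x,s)$ before hitting $\gamma$, but hits $\gamma$ later. Apply the strong Markov property at the exit from $B(x,s/4)$, and then \eqref{eq:harn} to the probability of hitting $\gamma$ after leaving $B(x,s)$. We get
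\begin{equation}\label{eq:late}
\sum_xq_x'\le CL^{-3/4}m(s/4)=o(m(s)).
\end{equation}
Put $\chi=p\sum_xq_x$. By \eqref{eq:mass} we have $\chi\ge L^{26}$ and $p|\gamma^*|\le L^{44}$.

\emph{Step 4: counting.} Condition on $\gamma$. Generate either one of the two forests by Wilson's algorithm, starting with independent walks $S^x$ from $w_x$, $x\in I$. Call $S^x$ \emph{local} if it hits $\gamma$ no later than its exit from $B(x,s)$. Let $K_-$ count the local walks that first hit $\gamma$ in $\gamma^x$. Let $K_+$ count the other local walks, and let $K_\infty$ count the walks that are not local. Each of the three is a sum of independent indicators over $x\in\gamma^*$, with standard deviation at most $L^{22}=o(\chi)$. Also $\E[K_\infty]=\chi$.

Let $\mathcal E$ be the event that some $S^x$ meets $B(x',s+1)$ for another $x'\in I$, or visits a marked vertex of $D_\gamma$ before leaving $B(x,s)$. By (S1),
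\[
\P(\mathcal E)\le Cp^2s^2\sum_{x,x'\in\gamma^*}G(x,x')+Cp^2s^2|\gamma^*|\le L^{-110}.
\]
By the Cauchy--Schwarz inequality, $\E[|I|;\mathcal E]=o(1)$. Off $\mathcal E$, every local walk attaches $w_x$ to the point where it first hits $\gamma$, by a path with no marked edge.

Let $J$ be the number of $x\in I$ for which $w_x$ is attached to $\gamma$, and put $J'=J-K_--K_+$. Off $\mathcal E$, $J'$ is the number of such $x$ whose walk is not local, so $J'\ge0$ there. By \eqref{eq:late}, $\E[J']\le p\sum_xq'_x=o(\chi)$. Hence $J'=o(\chi)$ in probability. For the first and second forests respectively, we conclude that w.h.p.
\begin{align*}
\#\{x\in I:w_x\in A_x\}&\le K_-+J'\le\E[K_-]+\chi/3,\\
\#\{x\in I:w_x\in E_x\}&\ge K_-+K_\infty-J'\ge\E[K_-]+2\chi/3.
\end{align*}
The number $\E[K_-]$ depends only on $\gamma$, so it is the same in both lines. Therefore \eqref{eq:nec} fails for some $x\in I$. This proves \eqref{eq:goal}.
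\end{proof}

\subsection{Proof of Proposition \ref{prop:C}}

We return to the radial rule, with its spine $\gamma$ and configuration $\omega$. Fire $\gamma\cap B_r$ $N$ times in $\omega$. Let $u$ be the odometer and $\tilde\omega$ the resulting configuration. By Corollary \ref{cor:dead}, w.h.p.\ $u$ vanishes outside $B_{r_1/2}$, and then $\tilde\omega=\omega$ outside $B_{r_1}$.

By Lemma \ref{lem:explore}, there is a unique $\tilde\xi\in\Rec_{\Lambda_0}$ with spine $\gamma$ and restriction $\tilde\omega$. Firing permutes $\Rec_{D_\gamma}$, so $\tilde\xi$ also has law $\bP$. We claim that
\begin{equation}\label{eq:same}
\text{w.h.p.}\quad\tilde\xi=\xi\ \text{ on }\gamma\setminus Z.
\end{equation}

The vertices of the spine burnt in stages 1 and 2 are exactly those of $Z$. Off the spine, these stages burn the same sets as the following procedure on $\omega$: exhaust from $\Lambda^c$, and then exhaust from $\Lambda^c\cup Z$ the edges with head in $B_{r_3}$. Compare this with the \emph{restricted} procedure that never tests an edge with head in $B_{r_1}$.

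The outcome of the first part can be obtained by running its restricted version and then lifting the restriction. Every additional vertex burnt in this way has a path through $B_{r_1}$. By Lemma \ref{lem:explore} and Corollary \ref{cor:dead}, w.h.p.\ all additional vertices lie in $B_{r_2/2}$. In that case, the outcome of both parts can be obtained by running both restricted parts, and then exhausting from $\Lambda^c\cup Z$ the edges with head in $B_{r_3}$. For the same reason, w.h.p.\ all additional vertices again lie in $B_{r_2/2}$.

The same statements hold for $\tilde\omega$, and the restricted procedure does not see the heights in $B_{r_1}$. So w.h.p., for $\xi$ and $\tilde\xi$, each of stages 1 and 2 burns the same vertices outside $B_{r_2/2}$. The two explorations then enter stage 3 with the same failed edges and the same available edges at every unburnt vertex outside $B_{r_2}$. In stage 3 the outcomes are dictated by $\gamma$ on the spine and by the common heights off it. So this stage runs identically for $\xi$ and $\tilde\xi$. By (S3), it burns all of $\gamma\setminus Z$. A height is determined by the number of tests made at its vertex, so \eqref{eq:same} follows.

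Now let $k=\max\{U(r),1\}$, and define
\[
s=u+1_{A(\tilde\xi)}+k-1.
\]
On $\gamma\cap B_r$, which lies in $Z$ by (S3), we have $s\ge N\ge v$. On $Z\setminus B_r$ we have $s\ge k\ge v$, and outside $\Lambda$ we have $v=0$. On $\Lambda\setminus Z$, the definition of $\tilde\omega$, \eqref{eq:same} and (S3) give $\xi-\Delta u=\tilde\xi$. Hence on this set
\[
\xi-\Delta s=\tilde\xi-\Delta1_{A(\tilde\xi)}\le7.
\]
So $v\le s$ by \eqref{eq:LA}. Lemma \ref{lem:block}, applied to $\tilde\xi$, shows that w.h.p.\ $s=k-1$ outside $B_{r_6}$. Thus $U(r_6)\le k-1$. This proves Proposition \ref{prop:C}, and with it Theorems \ref{thm:key}, \ref{thm:main} and \ref{thm:wave}.\qed

\end{document}
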